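\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\sO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Ca}{\mathcal{C}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\dlog}{dlog}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Liftability of canonical Gorenstein Fano threefolds]{Liftability of canonical Gorenstein Fano threefolds in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

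\begin{abstract}
We prove that every Fano threefold with canonical Gorenstein singularities over an algebraically closed field of characteristic $p>5$ lifts to the ring of Witt vectors.
The singularities need not be isolated or complete intersections, and no Frobenius splitting is assumed.
The main ingredient is a criterion which is valid in every characteristic: under mild hypotheses, a threefold with smooth anti-canonical members can have obstructed deformations only if its singular anti-canonical members lie on a quadric.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a \emph{canonical Gorenstein Fano threefold} we mean a normal projective threefold $Z$ with at worst canonical singularities such that $-K_Z$ is an ample Cartier divisor.
Smooth Fano threefolds, the toric threefolds given by reflexive polytopes, and the anti-canonical cones over smooth del Pezzo surfaces are examples.

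In positive characteristic, a basic question about a class of Fano varieties is whether all its members come from characteristic zero.
For smooth Fano threefolds, Kawakami--Tanaka \cite{KT1,KT2} answered it affirmatively, building on the classification of these threefolds.
Two new difficulties appear when canonical singularities are allowed.
First, no classification is available, even over the complex numbers.
Second, the singularities may be non-isolated, may fail to be complete intersections, and may have obstructed deformations, as the cones over del Pezzo surfaces of degree six and seven do \cite{Alt}.
Hence one cannot hope to lift $Z$ by showing that its obstruction space vanishes.

We settle the question for all canonical Gorenstein Fano threefolds in characteristic $p>5$.
We use the following terminology.

\begin{defn}
Let $X$ be a projective variety over an algebraically closed field $k$ of characteristic $p>0$.
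\begin{itemize}
\item $X$ \emph{lifts to $W(k)$} if it is the closed fiber of a flat projective scheme over the ring of Witt vectors $W(k)$.
\item $X$ is \emph{unobstructed over $W(k)$} if, for every surjection $A'\to A$ of Artinian local $W(k)$-algebras with residue field $k$, every deformation of $X$ over $A$ extends to $A'$.
\end{itemize}
\end{defn}

We prove three theorems.
The first one is a criterion for unobstructedness in terms of anti-canonical members. It requires no restriction on $p$.

\begin{thm}\label{criterion}
Let $X$ be a locally factorial projective threefold with isolated complete intersection singularities over an algebraically closed field $k$ of characteristic $p>0$. Assume the following.
\begin{enumerate}
\item[\textup{(a)}] $H^1(X,\sO_X)=H^2(X,\sO_X)=0$.
\item[\textup{(b)}] There are two smooth members of $|-K_X|$ which meet transversally along a non-empty connected curve.
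\item[\textup{(c)}] No non-zero quadratic form on $H^0(X,\sO_X(-K_X))$ vanishes at all the sections whose divisor is singular at some smooth point of $X$.
\end{enumerate}
Then $X$ is unobstructed over $W(k)$ and lifts to $W(k)$.
\end{thm}

The second one describes the anti-canonical system, and tells us when the criterion can be applied.

\begin{thm}\label{system}
Let $Z$ be a canonical Gorenstein Fano threefold over an algebraically closed field of characteristic $p>5$, and write $(-K_Z)^3=2g-2$.
Then $|-K_Z|$ has dimension $g+1$ and no fixed component, and one of the following holds.
\begin{enumerate}
\item[\textup{(1)}] $-K_Z$ is very ample and the anti-canonical ring is generated in degree one.
\item[\textup{(2)}] $|-K_Z|$ is base point free and defines a double cover of a threefold of minimal degree.
\item[\textup{(3)}] The image of the anti-canonical map is a surface of minimal degree.
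\end{enumerate}
\end{thm}

The third one is the goal of the paper.

\begin{thm}\label{main}
Let $Z$ be a canonical Gorenstein Fano threefold over an algebraically closed field $k$ of characteristic $p>5$.
\begin{enumerate}
\item[\textup{(1)}] $Z$ lifts to $W(k)$.
\item[\textup{(2)}] If $-K_Z$ is very ample, then every $\Q$-factorial terminalization of $Z$ is unobstructed over $W(k)$ and lifts to $W(k)$.
\end{enumerate}
\end{thm}

\begin{rem}
Let $X$ be a smooth weak Fano threefold in characteristic $p>5$ such that $|-K_X|$ defines a birational morphism.
Theorems \ref{system} and \ref{main}, applied to the Stein factorization of this morphism, show that $X$ is unobstructed over $W(k)$ and lifts to $W(k)$.
\end{rem}

\begin{rem}
We do not know whether the assumption $p>5$ is necessary in Theorem \ref{main} (1).
In the cases (2) and (3) of Theorem \ref{system}, we lift $Z$ itself and make no assertion about its terminalizations.
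\end{rem}

\subsection{Structure of the paper}
Section \ref{sec:pre} collects the results that we quote, together with a vanishing lemma.

Section \ref{sec:criterion} contains the proof of Theorem \ref{criterion}.
The obstruction space of $X$ is dual to $H^1(X,\Omega^1_X\otimes\omega_X)$.
Given a class $\eta$ in this group and an anti-canonical section $s$ with smooth divisor $S$, the class $s\eta$ restricts to zero in $H^1(S,\Omega^1_S)$.
In characteristic $p$ it may still be non-zero in the de Rham cohomology of the K3 surface $S$, where it is a multiple of the $2$-form.
We show that the coefficient is a quadratic form in $s$ which vanishes at the singular members, so that it is zero by (c).
The Cartier operator then shows that $\eta$ is a linear combination of classes of divisors disjoint from $S$, and such classes annihilate all obstructions.

Theorem \ref{system} is proved in Section \ref{sec:system} by studying the generic anti-canonical member.
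In Section \ref{sec:lift} we prove Theorem \ref{main}.
When $-K_Z$ is very ample, we verify (c) on a terminalization: if the dual variety of $Z$ lay on a quadric, a Hamiltonian vector field would produce a separable covering family of lines on $Z$.
In the other two cases we lift the anti-canonical ring directly.

\subsection{Related results}
Over the complex numbers, unobstructedness is due to Namikawa \cite{Nam} for terminal Gorenstein Fano threefolds, and to Minagawa \cite{Min} and Sano \cite{San} for weak Fano threefolds.
Theorem \ref{system} is classical there (see Shokurov \cite{Sho}, Reid \cite{Rei}, and Jahnke--Radloff \cite{JR}), and our proof adapts the argument of Shokurov and Reid.
The use of generic rather than general members follows Tanaka's treatment of smooth Fano threefolds \cite{Tan-Fano}; see also Shepherd-Barron \cite{SB}.

In positive characteristic, Kawakami--Nagaoka \cite[Proposition 3.1]{KN} showed that a Du Val del Pezzo surface with a smooth anti-canonical member is log liftable.
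Their method of restricting differential forms to such a member is used in Lemmas \ref{K3} and \ref{2forms} below.
For smooth prime Fano threefolds, \cite{KT1} works with anti-canonical K3 surfaces which are not superspecial.
Sato--Takagi \cite{ST-AN} proved unobstructedness for globally $F$-split Fano threefolds with isolated complete intersection singularities.
Vanishing theorems related to Lemma \ref{vanishing} appear in \cite{KT3}.
Jiang \cite{Jia} studies boundedness of threefolds of Fano type in large characteristic; results of that kind give liftability only when $p$ is sufficiently large.

\subsection{Notation}
Throughout, $k$ is an algebraically closed field of characteristic $p>0$.
Varieties are integral, and are defined over $k$ unless another field is named.
We use the same symbol for a Cartier divisor, its invertible sheaf, and their pullbacks.
\begin{itemize}
\item $X^\circ$: the smooth locus of a variety $X$.
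\item $\Omega^1_X$: the sheaf of K\"ahler differentials, with dual $T_X$.
\item $Z\Omega^i_U$, $B\Omega^i_U$: the sheaves of closed and of locally exact $i$-forms on a smooth variety $U$.
\item $R(X,L)=\bigoplus_{m\geq0}H^0(X,L^m)$.
\end{itemize}

\section{Preliminaries}\label{sec:pre}

\subsection{The Cartier operator}
We refer to \cite[Chapitre 0, \S2]{Ill} for the following facts.
On a smooth variety $U$, let $\iota\colon Z\Omega^1_U\to\Omega^1_U$ be the inclusion, whose cokernel is $B\Omega^2_U$.
The Cartier operator $\Ca\colon Z\Omega^1_U\to\Omega^1_U$ is $p^{-1}$-linear, commutes with pullbacks, has kernel $B\Omega^1_U$, and satisfies $\Ca(a^pf^{p-1}df)=a\,df$.
In the \'etale topology there is an exact sequence
\begin{equation}\label{logseq}
0\to\sO_U^\times/\sO_U^{\times p}\xrightarrow{\dlog}Z\Omega^1_U\xrightarrow{\iota-\Ca}\Omega^1_U\to0.
\end{equation}
We also recall that a finite-dimensional $k$-vector space with a bijective $p^{-1}$-linear endomorphism is equal to $N\otimes_{\FF_p}k$, where $N$ is the finite group of fixed vectors.

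\subsection{Canonical Gorenstein Fano threefolds}
Projective resolutions of threefolds exist by \cite{CP}. We need the following further results.

\begin{thm}\label{known}
Let $Z$ be a canonical Gorenstein Fano threefold in characteristic $p>5$.
\begin{enumerate}
\item[\textup{(1)}] There is a $\Q$-factorial terminalization, that is, a projective birational morphism $f\colon X\to Z$ such that $X$ is $\Q$-factorial and terminal and $K_X=f^*K_Z$.
\item[\textup{(2)}] $Z$ and $X$ are Cohen--Macaulay and have rational singularities.
\item[\textup{(3)}] $X$ has isolated hypersurface singularities and is locally factorial.
\item[\textup{(4)}] $Z$ is rationally chain connected.
\end{enumerate}
\end{thm}

\begin{proof}
See \cite{Bir} for (1), \cite{ABL,BK} for (2), and \cite{GNT} for (4).
A Gorenstein terminal threefold singularity is an isolated hypersurface singularity by \cite[\S6.2]{Tan-flop}.
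Such a singularity is factorial if it is $\Q$-factorial, by \cite[Theorem 3.6]{Dao}.
\end{proof}

Note that $f$ is an isomorphism over $Z^\circ$.
The next lemma is proved by the method of Ekedahl and Koll\'ar \cite[II.6]{Kol96}.

\begin{lem}\label{vanishing}
Suppose that $p>5$.
\begin{enumerate}
\item[\textup{(1)}] Let $T$ be a regular projective surface over a finitely generated extension $\kappa$ of $k$, and $A$ a semiample and big divisor with $K_T\cdot A\leq0$. Then $H^1(T,A^{-1})=H^1(T,\omega_T\otimes A)=0$.
\item[\textup{(2)}] If $Z$ is a canonical Gorenstein Fano threefold, then $H^1(Z,\omega_Z^m)=0$ for all $m\geq1$.
\end{enumerate}
\end{lem}

\begin{proof}
In (2), put $T=Z$, $A=-mK_Z$, and $\kappa=k$. Let $n=\dim T$.
We have $H^1(T,A^{-r})=0$ for $r\gg0$.
In (2) this holds because $Z$ is normal.
In (1) it follows from Serre duality, Serre vanishing, and \cite[Theorem 10.4]{Kol13} applied to the contraction defined by $A$.

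Suppose that $H^1(T,A^{-1})\neq0$.
After replacing $A$ by a multiple, we may assume that Frobenius kills a non-zero class in this group.
This class defines an inseparable cover $T'\to T$ of degree $p$ such that $T'$ is integral and Gorenstein and $\omega_{T'}$ is the pullback of $\omega_T\otimes A^{1-p}$ \cite[II.6.1]{Kol96}.
Let $T''$ be the normalization of an irreducible component of $(T'_{\overline\kappa})_{\mathrm{red}}$.
By the conductor formula and \cite[Theorem 4.2]{Tan-bc}, we have $K_{T''}+D\sim K_T-(p-1)A$ on $T''$ for some effective divisor $D$.

We apply bend and break \cite[Theorem II.5.8]{Kol96} to general complete intersection curves for ample classes tending to $A$.
Every curve through a general point of $T''$ has $A$-degree at least one, so we obtain
\[
((p-1)A-K_T)\cdot A^{n-1}\leq 2nA^n.
\]
This gives $p-1\leq4$ in (1) and $p-1<6$ in (2), contrary to $p\geq7$.
\end{proof}

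\subsection{Liftability of graded rings}

\begin{lem}\label{ring}
Let $L$ be an ample divisor on a projective variety $Z$.
Suppose that there is a graded $W(k)$-algebra $\mathcal R$, all of whose graded pieces are free of finite rank, such that $\mathcal R\otimes k\cong R(Z,L)$.
Then $Z$ lifts to $W(k)$.
\end{lem}

\begin{proof}
By Nakayama's lemma in each degree, lifts of homogeneous generators of $R(Z,L)$ generate $\mathcal R$.
Hence $\Proj\mathcal R$ is projective and flat over $W(k)$.
\end{proof}

\section{Proof of Theorem \ref{criterion}}\label{sec:criterion}

In this section $X$ is as in Theorem \ref{criterion} and $p$ is arbitrary. We put
\[
L=\omega_X^{-1},\quad V=H^0(X,L),\quad H=H^1(X,\Omega^1_X),\quad M=H^1(X,\Omega^1_X\otimes L^{-1}).
\]
By Serre duality, $M$ is dual to the obstruction space $\Ext^2(\Omega^1_X,\sO_X)$, and
\[
H^1(X,L^{-1})=H^2(X,L^{-1})=H^3(X,\sO_X)=0.
\]
Let $j\colon X^\circ\to X$ be the inclusion.
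The sheaf $\Omega^1_X$ has projective dimension at most one, hence depth at least two at closed points.
Thus $\Omega^1_X=j_*\Omega^1_{X^\circ}$, and $H\to H^1(X^\circ,\Omega^1_{X^\circ})$ is injective.
Similarly $H^0(X^\circ,\sO_X)=k$ and $H^1(X^\circ,\omega_X)=0$.
Every smooth member of $|L|$ is contained in $X^\circ$, since it is a Cartier divisor.

\begin{lem}\label{K3}
Let $s\in V$ have smooth divisor $S$. Then the following hold.
\begin{enumerate}
\item[\textup{(1)}] $S$ is a K3 surface, and $H^0(S,L^{-1})=H^1(S,L^{-1})=H^1(X,L)=0$.
\item[\textup{(2)}] Multiplication by $s$ maps $M$ isomorphically onto $\Ker(H\to H^1(S,\Omega^1_S))$.
\end{enumerate}
\end{lem}

\begin{proof}
(1): The sequence $0\to L^{-1}\to\sO_X\to\sO_S\to0$ shows that $S$ is connected with $H^1(S,\sO_S)=0$, and $\omega_S$ is trivial by adjunction.
Twisting it by $L^{-1}$ gives $H^i(S,L^{-1})\cong H^{i+1}(X,L^{-2})$ for $i=0,1$.
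These groups are independent of $S$, and they vanish for the members in (b).
Finally, $H^1(X,L)$ is dual to $H^2(X,L^{-2})$.

(2): We have $H^0(S,\Omega^1_S)=0$ by \cite{RS}.
By (1) and the conormal sequence, $H^0(S,\Omega^1_X|_S)=0$ and $H^1(S,\Omega^1_X|_S)\to H^1(S,\Omega^1_S)$ is injective.
Now use the sequence $0\to\Omega^1_X\otimes L^{-1}\to\Omega^1_X\to\Omega^1_X|_S\to0$.
\end{proof}

We shall compute on the $\mathbb G_m$-torsor $\widehat X=\Spec_{X^\circ}\bigoplus_{m\in\Z}L^m$, on which sections of $L^m$ are functions of weight $m$.
Let $e$ denote contraction with the Euler vector field.
Then $de+ed$ is multiplication by $m$ on forms of weight $m$.
Sections of $\Omega^i_{X^\circ}\otimes L^m$ are the $i$-forms of weight $m$ killed by $e$.
In weight zero we have an exact sequence of sheaves on $X^\circ$
\begin{equation}\label{euler}
0\to\omega_{X^\circ}\to(\Omega^3_{\widehat X})_0\xrightarrow{\ e\ }\Omega^2_{X^\circ}\to0.
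\end{equation}
The sheaf of $4$-forms of weight one is $\omega_{X^\circ}\otimes L=\sO_{X^\circ}$.
Hence its global sections are the constant multiples of a nowhere vanishing form $\Theta$.
If the divisor of $s\in V$ is singular at $x\in X^\circ$, then $ds$ vanishes at the points of $\widehat X$ over $x$.

\begin{lem}\label{2forms}
$H^0(X^\circ,\Omega^2_{X^\circ})=0$.
\end{lem}

\begin{proof}
Let $\beta$ be a $2$-form on $X^\circ$.
By \eqref{euler} we can write $\beta=e(b)$ with $b$ a global $3$-form of weight zero.
Then $ds\wedge b=l(s)\Theta$ for a linear form $l$ on $V$.
Condition (c), applied to $l^2$, gives $l=0$.
Applying $e$, we obtain $ds\wedge\beta=sb$.
Thus $\beta$ pulls back to zero on every smooth member $S$, and so the section of $\Omega^2_{X^\circ}|_S$ given by $\beta$ lies in $H^0(S,\Omega^1_S\otimes L^{-1})$.
This group is zero because $L|_S$ is effective.
As the smooth members cover a dense subset of $X$, we get $\beta=0$.
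\end{proof}

Put $\mathcal Z=j_*Z\Omega^1_{X^\circ}$. It comes with the two maps $\iota,\Ca\colon\mathcal Z\to\Omega^1_X$.

\begin{lem}\label{bijective}
Both $\iota$ and $\Ca$ induce bijections $H^1(X,\mathcal Z)\to H$.
\end{lem}

\begin{proof}
The map $\Ca\colon\mathcal Z\to\Omega^1_X$ is surjective, since $\Omega^1_X$ is generated additively by the forms $a\,df$.
Its kernel $j_*B\Omega^1_{X^\circ}$ contains $F_*\sO_X/\sO_X$, where $F$ is the Frobenius morphism, and the quotient has finite support.
Since $H^i(X,\sO_X)=0$ for $i=1,2,3$, the first and second cohomology groups of this kernel vanish.
Hence $\Ca$ is bijective on $H^1$, and $\dim H^1(X,\mathcal Z)=\dim H$.

The sheaf $\Omega^1_X/\mathcal Z$ embeds into $j_*\Omega^2_{X^\circ}$ by $d$, so it has no global sections by Lemma \ref{2forms}.
Therefore $\iota$ is injective on $H^1$, and hence bijective.
\end{proof}

From now on we identify $H^1(X,\mathcal Z)$ with $H$ by $\iota$.
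Then $\Ca$ is a bijective $p^{-1}$-linear endomorphism of $H$, and $H=N\otimes_{\FF_p}k$ with $N$ its group of fixed vectors.
Moreover, every class in $H$ has a restriction to $H^1(S,Z\Omega^1_S)$ for each smooth member $S$.
The next proposition is the key step.

\begin{prop}\label{quadric}
Let $\eta\in M$, and let $s\in V$ have smooth divisor $S$.
Then $s\eta$ restricts to zero in $H^1(S,Z\Omega^1_S)$.
\end{prop}

\begin{proof}
Take an affine open cover $\{U_i\}$ of $X^\circ$ and a cocycle $(\eta_{ij})$ representing $\eta$.
For every $s\in V$ we can write
\begin{equation}\label{cech}
s\eta_{ij}=z_{ij}(s)+a_j(s)-a_i(s),
\end{equation}
where $a_i(s)$ is a $1$-form on $U_i$ and $(z_{ij}(s))$ is a cocycle of closed forms representing the restriction of $s\eta\in H^1(X,\mathcal Z)$.
Making these choices on a basis of $V$, we may assume that they are linear in $s$.

On $\widehat X$ we have $e(d\eta_{ij})=-\eta_{ij}$ and $e(ds)=s$. Hence the $3$-forms $ds\wedge d\eta_{ij}$, which have weight zero, satisfy
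\[
e(ds\wedge d\eta_{ij})=s\,d\eta_{ij}+ds\wedge\eta_{ij}=d(s\eta_{ij})=da_j(s)-da_i(s).
\]
By \eqref{euler} and $H^1(X^\circ,\omega_X)=0$, there are $3$-forms $b_i(s)$ of weight zero over $U_i$, again linear in $s$, with
\[
e(b_i(s))=da_i(s),\qquad b_j(s)-b_i(s)=ds\wedge d\eta_{ij}.
\]
The $4$-forms $ds\wedge b_i(s)$ have weight one and agree on overlaps. Therefore
\[
ds\wedge b_i(s)=q(s)\Theta
\]
for a quadratic form $q$ on $V$.
If the divisor of $s$ is singular at a point of $X^\circ$, then the left-hand side vanishes somewhere, and so $q(s)=0$.
By (c) we conclude that $q=0$.

Applying $e$, we now get $ds\wedge da_i(s)=s\,b_i(s)$.
When the divisor $S$ of $s$ is smooth, this says that the pullback of $a_i(s)$ to $S$ is closed.
By \eqref{cech}, the pullback of $(z_{ij}(s))$ to $S$ is then the coboundary of a cochain of closed forms.
\end{proof}

For a Cartier divisor $E$ on $X$, we write $c_1(E)\in H$ for the image of its class under $\dlog$.

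\begin{prop}\label{divisors}
Let $S$ be one of the members in \textup{(b)}, with equation $s$.
Then $sM$ is spanned by classes $c_1(E)$, where $E$ runs over divisors whose support is disjoint from $S$.
\end{prop}

\begin{proof}
Let $s'\in V$ have smooth divisor.
By Proposition \ref{quadric} and Lemma \ref{K3} (2), the subspace $s'M\subset H$ is stable under $\Ca$.
It is therefore of the form $N'\otimes k$ for a subgroup $N'\subset N$ of dimension $\dim M$.
There are finitely many such subgroups, and for each of them the condition $s'M\subset N'\otimes k$ is linear in $s'$.
Hence there is a single subgroup $N_0$ with $s'M=N_0\otimes k$ for all $s'$ with smooth divisor.

Fix $x\in N_0$. It suffices to show that $x=c_1(E)$ with $E$ disjoint from $S$.
By Proposition \ref{quadric}, $x$ restricts to zero in $H^1(S',Z\Omega^1_{S'})$ for every smooth member $S'$.
Since $\Ca x=x$, the sequence \eqref{logseq} shows that $x|_{X^\circ}$ comes from a class $\xi\in H^1_{\text{\'et}}(X^\circ,\sO^\times/\sO^{\times p})$.

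Let $C$ be the curve in (b), let $\widetilde X\to X$ be its blow-up, and let $G\cong C\times\PP^1$ be the exceptional divisor.
The pencil spanned by the two members gives a morphism $\pi\colon\widetilde X\to\PP^1$.
Choose a non-empty affine open subset $\Delta\subset\PP^1$ over which $\pi$ is smooth, and put $U=\pi^{-1}(\Delta)$.
We claim that the pullback $\xi_U$ of $\xi$ to $U$ is zero. Let $x_U\in H^1(U,Z\Omega^1_U)$ be the pullback of $x$.

The fibers of $U\to\Delta$ are K3 surfaces.
Thus $H^1(U,\pi^*\Omega^1_\Delta)=0$, and $R^1\pi_*\Omega^1_{U/\Delta}$ is locally free and commutes with base change.
Since $\iota x_U$ vanishes on every fiber, it vanishes in $H^1(U,\Omega^1_U)$.
Hence $x_U$ is the coboundary of some $\beta\in H^0(U,B\Omega^2_U)$.
On a fiber $S'$ the coboundary map $H^0(S',B\Omega^2_{S'})\to H^1(S',Z\Omega^1_{S'})$ is injective, because $H^0(S',\Omega^1_{S'})=0$.
So $\beta$ pulls back to zero on every fiber, that is, $\beta\in H^0(U,\pi^*\Omega^1_\Delta\otimes\Omega^1_{U/\Delta})=0$.
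This proves $x_U=0$.
By \eqref{logseq}, $\xi_U$ is the coboundary of an element of $H^0(U,\Omega^1_U)=H^0(\Delta,\Omega^1_\Delta)$.
It therefore comes from $H^1_{\text{\'et}}(\Delta,\sO^\times/\sO^{\times p})$, which is zero since the Picard and Brauer groups of $\Delta$ vanish.
The claim follows.

The Brauer group of $X^\circ$ injects into that of its function field.
By the claim, $\xi$ is thus the class of a divisor $D$, which is Cartier on $X$ by local factoriality.
Moreover, the class of $D$ in $\Pic U$ is divisible by $p$.
Every member of the pencil is smooth along the connected curve $C$.
Hence each fiber of $\pi$ has exactly one component meeting $G$, and that component has multiplicity one.
On $\widetilde X$ we can therefore write
\[
D\sim pD'+a\,\pi^*\sO_{\PP^1}(1)+E,
\]
where $E$ is supported on components of reducible fibers which do not meet $G$.
Intersecting with a fiber of $G\to C$, we see that $p$ divides $a$.
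Pushing forward to $X$ gives $x=c_1(D)=c_1(E)$, and $E$ is disjoint from $S$.
\end{proof}

It remains to see that these classes annihilate obstructions.

\begin{proof}[Proof of Theorem \ref{criterion}]
Let $A'\to A$ be a small extension with kernel isomorphic to $k$, and let $X_A$ be a deformation of $X$ over $A$.
Let $o\in\Ext^2(\Omega^1_X,\sO_X)$ be the obstruction to extending it to $A'$.
Take $S$ and $s$ as in Proposition \ref{divisors}.
It is enough to prove that $\langle o,\eta\rangle=0$ whenever $s\eta=c_1(E)$ with $E$ disjoint from $S$.

Since $H^1(X,L)=0$, the section $s$ extends to a section of $\omega_{X_A/A}^{-1}$. Let $S_A$ be its divisor.
The sheaf $\sO_X(E)$, with its natural trivialization along $S$, is a class in $H^1(X,\Ker(\sO_X^\times\to\sO_S^\times))$.
Since $H^2(X,\sO_X(-S))=0$, it extends to an invertible sheaf on $X_A$ trivialized along $S_A$.
Choose an affine cover $\{U_i\}$ on which this extension is given by transition functions equal to $1$ on $S_A$, and let $g_{ij}$ be their reductions to $X$.
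We may assume that each singular point of $X$ lies in only one $U_i$, and that this $U_i$ does not meet $S$.

Over each $U_i$ the pair $(X_A,S_A)$ extends to $A'$, since $U_i$ is either a smooth affine variety with a smooth divisor or an affine local complete intersection disjoint from $S$.
The overlaps are smooth and affine.
So the gluing isomorphisms of the pairs, together with those of the invertible sheaves and their trivializations along the divisors, extend to $A'$ as well.
The failure of the cocycle condition is a class in $H^2(X,\mathcal A)$, where $\mathcal A$ is the sheaf of infinitesimal automorphisms of these data.
It sits in the Atiyah extension
\[
0\to\sO_X(-S)\to\mathcal A\to T_X(-\log S)\to0
\]
given by the cocycle $(\dlog g_{ij})$.
Let $\theta\in H^2(X,T_X(-\log S))$ be the image of this class.
Then $\theta$ maps to $o$, and $\theta$ is killed by the connecting homomorphism to $H^3(X,\sO_X(-S))$.

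Up to sign, the connecting homomorphism is the cup product with the class of $(\dlog g_{ij})$ in $H^1(X,\Ker(\Omega^1_X\to\Omega^1_S))$.
By Lemma \ref{K3} (1), this class comes from $H^1(X,\Omega^1_X(-S))=M$.
Its image in $H$ is $c_1(E)$, so it comes from $\eta$ by Lemma \ref{K3} (2).
Hence $\langle o,\eta\rangle=0$, and $X$ is unobstructed over $W(k)$.

In particular $X$ has a formal lifting.
An ample invertible sheaf extends to it since $H^2(X,\sO_X)=0$, and Grothendieck's existence theorem gives a projective lifting.
\end{proof}

\section{Anti-canonical systems}\label{sec:system}

In the rest of the paper, $p>5$ and $Z$ is a canonical Gorenstein Fano threefold.
We put $L=-K_Z$, $V=H^0(Z,L)$, and $R=R(Z,L)$, and fix a $\Q$-factorial terminalization $f\colon X\to Z$.

\begin{lem}\label{RR}
We have $H^i(Z,\sO_Z)=0$ for $i>0$. Moreover, $L^3=2g-2$ for an integer $g\geq2$, and $\dim V\geq g+2$.
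\end{lem}

\begin{proof}
By Lemma \ref{vanishing} (2) and Serre duality, $H^i(Z,L^m)=0$ for $i\geq2$ and $m\geq0$.
In particular the Picard scheme is smooth, and its identity component is an abelian variety since $Z$ is normal.
It is trivial by Theorem \ref{known} (4), so $H^1(Z,\sO_Z)=0$.
The polynomial $\chi(Z,L^m)$ changes sign under $m\mapsto-1-m$ and takes the value $1$ at $m=0$. Hence
\[
\chi(Z,L^m)=\tfrac1{12}m(m+1)(2m+1)L^3+2m+1,
\]
and we take $m=1$.
\end{proof}

Let $\varphi$ be the rational map defined by $|L|$, and $\Sigma$ its image.
Take a resolution $Y\to X$ on which the movable part $|M|$ of $|L|$ is base point free.
Let $F$ be the fixed part of $|L|$ on $X$.

\begin{lem}\label{pencil}
$\dim\Sigma\geq2$.
\end{lem}

\begin{proof}
Suppose that $\Sigma$ is a curve.
Since $H^1(Y,\sO_Y)=0$, the Stein factorization of $Y\to\Sigma$ is a fibration over $\PP^1$.
Thus $L\sim aS+F$ on $X$, where $S$ is a prime divisor moving in a pencil and $a=\dim V-1\geq g+1$.
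All intersection numbers on $X$ are integers by Theorem \ref{known} (3).

From $2g-2\geq aL^2S$ we get $L^2S=1$.
Then $1=aLS^2+LSF$ gives $LS^2=0$ and $LSF=1$.
So $F$ has a component $F_1$ of multiplicity one with $LSF_1=1$. We have
\[
2g-2\geq a+L^2F_1\geq2a+LF_1^2,
\]
and hence $LF_1^2\leq-4$.
By adjunction, a resolution $T$ of $F_1$ satisfies $(K_T+L)\cdot L\leq LF_1^2\leq-4$.

If $L$ is big on $T$, then $K_T\cdot L<0$ and $\chi(T,\sO_T)\leq1$.
Lemma \ref{vanishing} (1) and Riemann--Roch give $h^0(T,K_T+L)\leq-1$, which is absurd.
Otherwise $L$ defines a fibration of $T$ over a curve, and $L\equiv d\Phi$ for a general fiber $\Phi$ and some rational number $d>0$.
Then $d(S\cdot\Phi)=1$, so $d\leq1$.
Hence $(K_T+L)\cdot L=dK_T\cdot\Phi\geq-2$, again a contradiction.
\end{proof}

Let $\kappa$ be the function field of the projective space $|L|$, and $\overline S\subset Z_\kappa$ the generic member.

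\begin{prop}\label{elephant}
The following hold.
\begin{enumerate}
\item[\textup{(1)}] $\dim V=g+2$, and $|L|$ has no fixed component on $Z$.
\item[\textup{(2)}] $\overline S$ is normal, and its minimal resolution $T$ satisfies $K_T\sim0$, $H^0(T,\sO_T)=\kappa$, and $H^1(T,\sO_T)=0$.
\item[\textup{(3)}] $H^1(Z,L^m)=H^2(Z,L^m)=0$ for all $m\in\Z$. In particular, $R$ is Gorenstein.
\end{enumerate}
\end{prop}

\begin{proof}
Let $T_Y\subset Y_\kappa$ be the generic member of $|M|$.
It is regular, and it is geometrically irreducible by Lemma \ref{pencil} and Bertini's theorem.
If a non-constant ratio $s'/s$ of elements of $V$ is a $p$-th power, then its $p$-th root is again of the form $s''/s$ with $s''\in V$.
So some ratio is not a $p$-th power, that is, $d\varphi\neq0$.
It follows that $T_Y$ is geometrically reduced, and $H^0(T_Y,\sO_{T_Y})=\kappa$.

Let $S\sim L-F$ be the image of $T_Y$ in $X_\kappa$. By adjunction,
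\[
L\cdot K_{T_Y}\leq L(K_X+S)S=-LFS\leq0.
\]
Since $Z$ is canonical, $K_Y+L$ is effective and $h^0(Y,K_Y+L)=1$.
Restricting $K_Y+L+M$ to $T_Y$, we obtain $h^0(T_Y,K_{T_Y}+L)\geq\dim V-1$.
By Lemma \ref{vanishing} (1) and Riemann--Roch,
\begin{equation}\label{ineq}
g+1\leq\dim V-1\leq\chi(\sO_{T_Y})+g-1-\tfrac12L^2F+\tfrac12L\cdot K_{T_Y}.
\end{equation}
Thus $\chi(\sO_{T_Y})\geq2$, so $K_{T_Y}$ is effective and $L\cdot K_{T_Y}=0$.
By the Hodge index theorem an effective divisor orthogonal to $L$ does not move, so $h^0(K_{T_Y})=1$.
Hence $\chi(\sO_{T_Y})=2$ and $H^1(\sO_{T_Y})=0$.
Now \eqref{ineq} gives $\dim V=g+2$ and $L^2F=0$, which proves (1).

By (1), $\overline S$ is an integral Gorenstein surface birational to $T_Y$, with trivial dualizing sheaf.
On the minimal resolution $T$ of its normalization we have $K_T+D\sim0$, where $D$ is effective and contains the conductor.
Since $h^0(K_T)=1$, we get $D=0$, and (2) follows.

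By (2) and Lemma \ref{vanishing} (1), $H^1(\overline S,L^m)\subset H^1(T,L^m)=0$ for all $m$.
Hence $H^1(Z_\kappa,L^{m-1})\to H^1(Z_\kappa,L^m)$ is surjective for all $m$.
The assertion (3) follows from Lemma \ref{vanishing} (2) and Serre duality.
\end{proof}

By (3), the ring $R(T,L)$ is the quotient of $R\otimes\kappa$ by the equation of $\overline S$.
On $T$, write $|L|=|N|+B$ with $N$ the movable part and $B$ the fixed part. The divisor $N$ is semiample by Zariski's theorem.

\begin{lem}\label{hodge}
If $L\sim N'+B'$ on $T$ with $N'$ nef, $B'$ effective, and $N'^2=L^2$, then $B'=0$.
In particular, $B=0$ if $N$ is big.
\end{lem}

\begin{proof}
We have $(L+N')\cdot B'=0$, so $L\cdot B'=N'\cdot B'=B'^2=0$. The Hodge index theorem gives $B'=0$.
If $N$ is big, then $2+N^2/2=h^0(N)=h^0(L)=2+L^2/2$ by Lemma \ref{vanishing} (1).
\end{proof}

We treat the two possible dimensions of $\Sigma$ in turn.

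\begin{prop}\label{dim3}
If $\dim\Sigma=3$, then \textup{(1)} or \textup{(2)} of Theorem \ref{system} holds.
\end{prop}

\begin{proof}
Here $N$ is big, so $B=0$ and the base locus of $|L|$ on $Z$ is finite.
Hence $\deg\varphi\cdot\deg\Sigma\leq2g-2$, with equality only if $|L|$ is base point free.
On the other hand $\deg\Sigma\geq g-1$.
If $\deg\varphi\geq2$, we are therefore in the case (2).

Suppose that $\deg\varphi=1$.
Two general sections $s_1,s_2\in V$ cut out a Gorenstein curve $C$ with $\omega_C\cong L|_C$.
It is irreducible and generically reduced by Bertini's theorem, hence integral, and $\varphi|_C$ is birational.
By Proposition \ref{elephant} (3), $R/(s_1,s_2)=R(C,\omega_C)$.
In any characteristic, the canonical ring of an integral Gorenstein curve with birational canonical map is generated in degree one \cite[\S\S2, 4, 5]{KM}.
Thus $R$ is generated in degree one, and we are in the case (1).
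\end{proof}

\begin{prop}\label{dim2}
Suppose that $\dim\Sigma=2$. Then the following hold.
\begin{enumerate}
\item[\textup{(1)}] $\Sigma$ has minimal degree $g$, the morphism $Y\to\Sigma$ is its own Stein factorization, and its general fiber has $L$-degree one.
\item[\textup{(2)}] $|N|$ is base point free and defines a fibration $T\to\Lambda$ over the generic hyperplane section $\Lambda$ of $\Sigma$. The curve $B$ is a section of it, with $B^2=-2$ and $L\cdot B=g-2$.
\end{enumerate}
\end{prop}

\begin{proof}
(1): Let $Y\to\Sigma'\to\Sigma$ be the Stein factorization, and $\Lambda\subset\Sigma'_\kappa$ the pullback of the generic hyperplane.
Then $\sO_\Lambda$ is the direct image of $\sO_{T_Y}$, so $\Lambda$ is a regular curve with $H^0(\sO_\Lambda)=\kappa$ and $H^1(\sO_\Lambda)=0$.
As $h^0(\Lambda,\sO(1))=h^0(T,L)=g+1$, the degree of $\sO_\Lambda(1)$ is $g$.
Since $\deg\Sigma\geq g$, the surface $\Sigma$ has minimal degree.
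It is therefore normal \cite{EH}, and $\Sigma'=\Sigma$.
For a general fiber $\ell$ we have $g(L\cdot\ell)=LM^2\leq L^3=2g-2$. So $L\cdot\ell=1$.

(2): By (1), $L\cdot N=LM^2=g$.
If $N$ were big, then $N=L$ and $g=2$.
In that case $\Sigma$ is a quadric and contains a line, so $\Lambda\cong\PP^1_\kappa$ and $N$ is divisible by two. This contradicts $N^2=2$.
Thus $N^2=0$, and $|N|$ defines a morphism $T\to\Lambda$.

Since $N\cdot B=g$, the divisor $B$ has exactly one horizontal component $B_0$, which has multiplicity one and is a section.
By adjunction $B_0^2=-2$.
Then $N+B_0$ is nef with square $2g-2$, and $B=B_0$ by Lemma \ref{hodge}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{system}]
Combine Lemma \ref{pencil} with Propositions \ref{elephant} (1), \ref{dim3}, and \ref{dim2} (1).
\end{proof}

\section{Liftability}\label{sec:lift}

We keep the notation of Section \ref{sec:system} and go through the three cases of Theorem \ref{system}.

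\subsection{The very ample case}
In this subsection we assume that $Z\subset\PP^{g+1}$ is as in Theorem \ref{system} (1).
We check the conditions (b) and (c) of Theorem \ref{criterion} for $X$.
For the singularities of a general hyperplane section of $Z$ itself, compare \cite{ST-hyp}.

\begin{lem}\label{smooth}
A general member of $|-K_X|$ is smooth, and two general members meet transversally along a non-empty connected curve.
\end{lem}

\begin{proof}
A general linear subspace of codimension two avoids the singular locus of $Z$.
By Bertini's theorem, it is thus enough to prove that a general member is smooth over each curve $\Gamma$ in the singular locus.

Over $\Spec\sO_{Z,\Gamma}$, the morphism $f$ is a crepant resolution of a rational double point with residue field $k(\Gamma)$ (cf.\ \cite[\S24]{Lip}).
Let $E_i$ be its exceptional curves, and put $\kappa_i=H^0(E_i,\sO_{E_i})$ and $d_i=[\kappa_i:k(\Gamma)]$.
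Each $E_i$ is an integral conic over $\kappa_i$ with $E_i^2=-2d_i$, by adjunction and \cite[Lemma 10.6]{Kol13}.
If $E_i$ and $E_j$ are distinct and meet, the positive integers $(E_i\cdot E_j)/d_i$ and $(E_i\cdot E_j)/d_j$ have product at most three, by negative definiteness.
So all the $d_i$ have the same $p$-adic valuation.
This valuation is zero, because the fundamental cycle has self-intersection number $-2$.
Therefore the fields $\kappa_i$ and the residue fields of the intersection points are separable over $k(\Gamma)$.
As $p\neq2$, each $E_i$ is smooth over $\kappa_i$ outside at most one $\kappa_i$-rational point.

It follows that, for a dense smooth open subset $\Gamma_0\subset\Gamma$, the set $f^{-1}(\Gamma_0)$ lies in $X^\circ$ and is a union of locally closed subvarieties which are smooth over $\Gamma_0$.
For $x\in f^{-1}(\Gamma_0)$, the image of $df_x$ then contains the tangent line of $\Gamma$.
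A general hyperplane meets $\Gamma$ transversally at points of $\Gamma_0$, so its pullback is smooth over $\Gamma$.
\end{proof}

\begin{prop}\label{noquadric}
No non-zero quadratic form on $V$ vanishes at all the hyperplanes which are tangent to $Z$ at a point of $Z^\circ$.
\end{prop}

\begin{proof}
By projective normality, Proposition \ref{elephant} (3), and $H^3(Z,\sO_Z)=0$, the ideal sheaf of $Z$ is $4$-regular.
Hence the homogeneous ideal of $Z$ is generated in degrees at most $4<p$.

Let $\widehat Z\subset V^\vee\setminus\{0\}$ be the cone over $Z^\circ$, and let
\[
\mathcal N=\{(x,s)\in\widehat Z\times V\mid s \text{ vanishes on } T_x\widehat Z\}
\]
be its conormal bundle.
This is a smooth irreducible Lagrangian subvariety of $V^\vee\times V$.
Suppose that the assertion fails.
Choose a non-zero form $q$ on $V$ of degree one or two which vanishes on $\mathcal N$, with the degree as small as possible.
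Put $w(s)=dq_s\in V^\vee$.
By minimality and $p\neq2$, the map $w$ does not vanish identically on $\mathcal N$.

Since $\mathcal N$ is Lagrangian and $q|_{\mathcal N}=0$, the Hamiltonian vector field $\partial=(w(s),0)$ is tangent to $\mathcal N$.
Let $P$ be an equation of $Z$ of degree at most four.
Then every $\partial^iP$ vanishes on $\mathcal N$, and Taylor's formula gives
\[
P(x+tw(s))=\sum_{i=0}^4\frac{t^i}{i!}(\partial^iP)(x,s)=0\qquad\text{for }(x,s)\in\mathcal N.
\]

Suppose first that $w(s)\in kx$ for all $(x,s)\in\mathcal N$.
Then $w$ is not constant, so it is linear.
Its image contains a dense subset of $\widehat Z$, so it is bijective.
The fibers of $\mathcal N\to\widehat Z$ are then the lines $w^{-1}(kx)$.
Thus $Z$ is a hypersurface contained in the quadric $q(w^{-1}x)=0$.
This is impossible, because an anti-canonically embedded hypersurface in $\PP^4$ is a quartic.

Hence $x$ and $w(s)$ are linearly independent on a dense open subset $\mathcal N_0$, and they span a line in $Z$.
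The resulting morphism $\mathcal N_0\times\PP^1\to Z$ is dominant and separable, since its restriction to $t=0$ is the smooth projection to $Z^\circ$.
We can therefore choose a smooth surface $\mathcal N_1\subset\mathcal N_0$ such that $u\colon\mathcal N_1\times\PP^1\to Z$ is generically \'etale.
Since $Z$ is canonical, a local generator of $\omega_Z$ is regular along every divisor over $Z$, and so it pulls back to a regular $3$-form.
Thus $K_{\mathcal N_1\times\PP^1}-u^*K_Z$ is effective.
But its degree on a general $\PP^1$ is $-2+1<0$, a contradiction.
\end{proof}

\begin{prop}\label{case1}
$X$ is unobstructed over $W(k)$, and both $X$ and $Z$ lift to $W(k)$.
\end{prop}

\begin{proof}
By Theorem \ref{known}, Lemmas \ref{RR} and \ref{smooth}, and Proposition \ref{noquadric}, the threefold $X$ satisfies all the assumptions of Theorem \ref{criterion}.
Let $\mathcal X$ be a lifting of $X$.
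We have $H^1(X,L^m)=H^1(Z,L^m)=0$ for all $m$.
Hence $\bigoplus_{m\geq0}H^0(\mathcal X,\omega_{\mathcal X/W(k)}^{-m})$ reduces to $R$, and Lemma \ref{ring} applies.
\end{proof}

\subsection{Double covers}

\begin{prop}\label{case2}
In the case \textup{(2)} of Theorem \ref{system}, $Z$ lifts to $W(k)$.
\end{prop}

\begin{proof}
By the classification of varieties of minimal degree \cite{EH}, $\Sigma$ is a smooth quadric, $\PP^3$, a rational normal scroll (possibly a cone), or the cone over the Veronese surface.
All of these except the first are normal toric varieties.

Since $p\neq2$, we have $\varphi_*\sO_Z=\sO_\Sigma\oplus\sO_\Sigma(-D)$ for a Weil divisor $D$, and the multiplication is given by a section $b\in H^0(\Sigma,2D)$.
If $H$ denotes the hyperplane class, then
\[
R_m=H^0(\Sigma,mH)\oplus H^0(\Sigma,mH-D).
\]
In the toric case we take $H$ and $D$ torus-invariant, and lift $\Sigma$, $H$, and $D$ using the same fan over $W(k)$.
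The modules of sections of $iH+jD$ are free on the same lattice points as over $k$.
If $\Sigma$ is a smooth quadric, then $D$ is linearly equivalent to a multiple of $H$, and all these sections lift to any quadric lifting $\Sigma$.
In either case a lift of $b$ defines a graded algebra as in Lemma \ref{ring}.
\end{proof}

\subsection{The case with base points}
Finally, we assume that $\dim\Sigma=2$.

\begin{prop}\label{case3a}
If $g=2$, then $R$ is a complete intersection and $Z$ lifts to $W(k)$.
\end{prop}

\begin{proof}
As in the proof of Proposition \ref{dim2}, $\Lambda\cong\PP^1_\kappa$.
So $L\sim2E+B$ on $T$, where $E$ is the fiber class.
For $0\leq j\leq m$ put $D_{m,j}=2mE+jB$. The spaces $H^0(T,D_{m,j})$ filter $H^0(T,L^m)$.

For $j\geq1$, the divisor $D_{m,j}\sim jL+2(m-j)E$ is semiample and big, so its higher cohomology vanishes by Lemma \ref{vanishing} (1).
Thus $h^0(D_{m,1})=2m+1=h^0(D_{m,0})$.
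Moreover, for $j\geq2$ the restriction
\[
H^0(T,D_{m,j})\to H^0(B,\sO_{\PP^1}(2m-2j))
\]
is surjective, with kernel $H^0(T,D_{m,j-1})$.
In particular there are $x\in H^0(T,L^2)$ and $y\in H^0(T,L^3)$ which vanish nowhere on $B$.
The products of a monomial of degree $j$ in $x$ and $y$ with $m-j$ elements of $H^0(T,L)$ span the $j$-th graded piece of the filtration.

Hence $R(T,L)$ has five generators, and $R$ has six.
Since $R$ is Gorenstein of dimension four, it has codimension at most two.
It is therefore a graded complete intersection by Serre's theorem.
Lifting its equations and applying Lemma \ref{ring}, we get the assertion.
\end{proof}

\begin{prop}\label{case3b}
If $g\geq3$, then $Z$ lifts to $W(k)$.
\end{prop}

\begin{proof}
We shall identify $R$ with a section ring of a Weierstrass fibration over a Hirzebruch surface.

\emph{Step 1: the base curve.}
Since $L\cdot B>0$, the curve $B$ is not contracted by $T\to\overline S$.
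Every contracted curve is orthogonal to $L=N+B$, hence disjoint from $B$.
Thus $T\to\overline S$ is an isomorphism near $B$, and the base scheme $\Gamma\subset Z$ of $|L|$ satisfies $\Gamma_\kappa\cong B$.
It follows that $\Gamma\cong\PP^1$.
Also $Z$ is smooth along $\Gamma$, because the Cartier divisor $\overline S$ is regular along $\Gamma_\kappa$.

Let $Z'\to Z$ be the blow-up of $\Gamma$, with exceptional divisor $G$.
Then $\varphi$ becomes a morphism $\pi\colon Z'\to\Sigma$, and
\[
L\sim H+G,\qquad K_{Z'}\sim-H,
\]
where $H$ is the hyperplane class of $\Sigma$.
By Proposition \ref{dim2} (1), $G\to\Sigma$ is birational.
As $H$ has degree one on the rulings of the Hirzebruch surface $G$, there are two possibilities.
Either $G\cong\Sigma$, or $\Sigma$ is the cone over the rational normal curve of degree $g$ and $G$ is the blow-up of its vertex.

In both cases $\pi$ factors through a morphism $\rho\colon U\to G$ on a neighborhood $U$ of $G$.
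To see this in the second case, let $x\in G$ lie over the vertex.
In the factorial ring $\sO_{Z',x}$, the ideal of the vertex is generated by elements $cu^iv^{g-i}$, $0\leq i\leq g$, with $u$ and $v$ coprime.
Its restriction to $G$ defines a smooth curve and $g\geq2$, so $u$ or $v$ is a unit.
The ideal is thus principal, as required.
Since $\rho|_G$ is the identity, we may assume that $\rho$ is smooth.

\emph{Step 2: the Weierstrass model.}
The generic fiber $\mathcal E$ of $\pi$ is a regular curve of genus one over $k(G)$, with a rational point given by $G$.
It is an elliptic curve because $p>3$.

Locally on $G$, take a generator $\tau$ of $\omega_G$, and the generator $\theta$ of $\omega_{Z'}$ given by a local trivialization of $\sO_\Sigma(H)$.
Then $\alpha=\theta/\tau$ is an invariant differential on $\mathcal E$, well defined up to a local unit on $G$.
These differentials are the local generators of an invertible sheaf $\mathcal L$ on $G$.
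Write $\mathcal E$ as $y^2=x^3+ax+b$ with $\alpha=dx/y$.
The coefficients $a$ and $b$ define rational sections of $\mathcal L^4$ and $\mathcal L^6$.

We claim that these sections are regular.
Let $t$ be a uniformizer at a prime divisor of $G$.
Over its local ring, a N\'eron differential of $\mathcal E$ is $t^n\alpha$ for some $n\in\Z$.
By the N\'eron mapping property, $t^n\alpha$ is a regular relative form on the smooth scheme $U$.
Since $\alpha$ generates $\omega_{U/G}$, we get $n\geq0$.
Now $a$ and $b$ are $t^{4n}$ and $t^{6n}$ times the coefficients of a minimal equation, which proves the claim.

Let $P\to G$ be the Weierstrass fibration defined by $(\mathcal L,a,b)$, and $G_P$ its zero section.
The threefold $P$ is normal and Gorenstein, and it is smooth along $G_P$.
The forms $\theta$ generate $\omega_P$ as well as $\omega_{Z'}$.
So the birational map $Z'\dashrightarrow P$ over $\Sigma$ is crepant, and it takes $G$ to $G_P$.

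A prime divisor on $Z'$ other than $G$ thus has discrepancy zero over $P$.
Its center is not contained in $G_P$, because $P$ is smooth there.
The same holds with the roles of $(Z',G)$ and $(P,G_P)$ exchanged.
Comparing orders of poles inside the common function field, we obtain
\[
R=R(Z',H+G)=R(P,H+G_P).
\]

\emph{Step 3: the lifting.}
The toric surface $G$ lifts to $W(k)$ together with $H$ and $\mathcal L$, and all sections of the sheaves $H^m\otimes\mathcal L^j$ lift.
Lifts of $a$ and $b$ define a Weierstrass fibration over this lifting.
Both over $k$ and over $W(k)$, the direct image of $\sO(mG_P)$ is
\[
\sO\oplus\mathcal L^{-2}\oplus\mathcal L^{-3}\oplus\dots\oplus\mathcal L^{-m}.
\]
Hence the section ring of the lift of $H+G_P$ satisfies the assumption of Lemma \ref{ring}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{system}, the assertion (1) follows from Propositions \ref{case1}, \ref{case2}, \ref{case3a}, and \ref{case3b}.
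If $-K_Z$ is very ample, then we are in the case (1) of Theorem \ref{system}, and the assertion (2) is Proposition \ref{case1}.
\end{proof}

\end{document}
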